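\documentclass[reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\spt}{spt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Endpoint Fourier restriction for Ahlfors--David regular measures}
\author{Claude}
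\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an Ahlfors--David regular measure of dimension $s<d$ on $\R^d$ has a bi-Lipschitz image admitting $(p,q)$ Fourier restriction at an endpoint $q=\frac sd p'$, $p>1$, if and only if all weak tangents of its support are $1$-purely unrectifiable. For regular measures an endpoint estimate forces $\binom{p'}{p'/2}\le 2^{p'-d/s}$, and this threshold is sharp when $s<d/10$.
\end{abstract}

\maketitle

\section{Introduction}
Given a Radon measure $\mu$ on $\R^d$ and $1\le p,q<\infty$, we write $R_\mu(p\to q)$ for the estimate
\[
\|\hat f\|_{L^q(\mu)}\le C\|f\|_{L^p(\R^d)},\qquad f\in\mathcal S(\R^d).
\]
For a measure of dimension $s$, scaling requires $q\le\frac sd p'$. We say that $\mu$ admits \emph{endpoint restriction} if $R_\mu(p\to\frac sd p')$ holds for some $p>1$. Del Nin and Merlo \cite{DM} proved that such a measure is concentrated on a $1$-purely unrectifiable set, provided that $s<d$ and $0<\Theta^{*s}(\mu,\cdot)<\infty$ almost everywhere. They also asked which measures satisfy an endpoint estimate, and they pointed out that for Ahlfors--David regular (AD-regular) measures the available results are negative.

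Our first result says that for AD-regular measures unrectifiability is the only bi-Lipschitz invariant obstruction, once it is required uniformly in location and scale. A \emph{weak tangent} of a compact set $E$ is a local Hausdorff limit of sets $(E-x_n)/\vr_n$, with $x_n\in E$ and $\vr_n\to0$.

\begin{theorem}[Geometric characterization]\label{thm:geom}
Let $0<s<d$, and let $\mu$ be an AD-regular measure of dimension $s$ on $\R^d$ with compact support $E$. The following are equivalent.
\begin{enumerate}
\item[(i)] Every weak tangent of $E$ is $1$-purely unrectifiable.
\item[(ii)] $\Phi_\#\mu$ admits endpoint restriction for some bi-Lipschitz map $\Phi:E\to\R^d$.
\item[(iii)] There is $p>1$ such that for every $\zeta\in(0,1)$ the estimate $R_{\Phi_\#\mu}(p\to\frac sd p')$ holds for some $\Phi:\R^d\to\R^d$ with $\Lip(\Phi-\id)\le\zeta$.
\end{enumerate}
In particular, for all $0<s<d$ there are AD-regular measures of dimension $s$ on $\R^d$ which admit endpoint restriction.
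\end{theorem}

For the last assertion one can start from the Cantor set generated by the $2^d$ corner cubes of side $2^{-d/s}$. Condition (i) also allows connected sets, such as the von Koch curve. The proof gives an infinitesimal version as well.

\begin{corollary}[Characterization by tangent measures]\label{cor}
Let $0<s<d$ and suppose that $0<\Theta^s_*(\mu,x)\le\Theta^{*s}(\mu,x)<\infty$ for $\mu$-a.e. $x$. The following are equivalent.
\begin{enumerate}
\item[(i)] At $\mu$-a.e. point all tangent measures have $1$-purely unrectifiable support.
\item[(ii)] $\mu$ is concentrated on countably many compact sets $E_i$ such that each $\mu\llcorner E_i$ has a bi-Lipschitz image in $\R^d$ admitting endpoint restriction.
\end{enumerate}
\end{corollary}

Which exponents can occur? The known necessary condition for regular measures is $p'>2d/s$, that is $q>2$. It turns out that this is never the correct range. Put
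\[
c_P:=\int_0^1|\cos\pi t|^P\,dt=2^{-P}\binom{P}{P/2},
\]
and for $b>1$ let $P_*(b)$ be the unique solution of $c_P=2^{-b}$. H\"older's inequality gives $c_{2b}>c_2^b=2^{-b}$, so $P_*(b)>2b$. For instance $P_*(2)\approx9.7$, and $P_*(b)\sim\frac2\pi4^b$ as $b\to\infty$.

\begin{theorem}[Sharp exponent]\label{thm:sharp}
Let $0<s<d$ and $p>1$.
\begin{enumerate}
\item[(a)] If $\Theta_*^s(\mu,\cdot)>0$ on a set of positive $\mu$-measure and $R_\mu(p\to\frac sd p')$ holds, then $p'\ge P_*(d/s)$.
\item[(b)] If $s<d/10$ and $p'>P_*(d/s)$, then $R_\mu(p\to\frac sd p')$ holds for some compactly supported AD-regular measure $\mu$ of dimension $s$ on $\R^d$.
\end{enumerate}
\end{theorem}

The measure in (b) depends on $p$. We do not know whether (b) holds at $p'=P_*(d/s)$, or for $s\ge d/10$. In the latter case we only obtain the sufficiently large $p'$ provided by Theorem \ref{thm:geom}.

To our knowledge, no regular measure with $0<s<d$ was known to satisfy any endpoint estimate. Chen \cite{chen} and Chen--Seeger \cite{CS} excluded $q=2$ for such measures. Chen and Seeger also constructed irregular examples with $q=2$ when $d/s$ is an integer. The $L^2$ estimates of \L aba--Wang \cite{LW}, valid in all dimensions, and those of Shmerkin--Suomala \cite{SS} for regular random measures, do not reach the line $q=\frac sdp'$. For $L^2$ restriction theorems for general measures see \cite{mock,mitsis,BS}, and for recent developments see \cite{CFO,li}.

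We conclude with an outline of the proofs. Theorem \ref{thm:sharp}(a) holds because regular sets contain approximate Hilbert cubes of every dimension. Its counterpart in (b) is the sharp Hausdorff--Young inequality on binary cubes of Crmari\'c--Kova\v c--Shiraki \cite{CKS}. Sets satisfying (i) in Theorem \ref{thm:geom} are snowflakes, by work of Laakso and Tyson--Wu \cite{TW}. They can therefore be perturbed at all scales at once, in the manner of Assouad \cite{assouad}, and we do so randomly. Random maps were used to create Fourier decay by Ekstr\"om \cite{ekstrom}, and the passage from exponential sums to decoupling follows \cite{LW}. The main difficulty is that an endpoint estimate tolerates no loss, whereas Hilbert cubes persist under every perturbation. We handle this in Proposition \ref{prop:criterion}, where an extremizer argument reduces the endpoint estimate to an inequality for boundedly many, widely separated balls.

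\section{Proofs}

\subsection{Notation}
We fix $0<s<d$ and put $b:=d/s$ and $e(t):=e^{-2\pi it}$. Balls are closed, $T_{x,\vr}(y):=(y-x)/\vr$, and $T_{x,\vr}\mu$ is the pushforward of $\mu$. The lower and upper $s$-densities are $\Theta^s_*$ and $\Theta^{*s}$. A measure is AD-regular if $\mu(B(x,\vr))\approx\vr^s$ for $x\in\spt\mu$ and $\vr\le\diam\spt\mu$. A set is $1$-purely unrectifiable if it meets every Lipschitz curve in a set of zero length. A function has \emph{spectrum} in $\Omega$ if it is the Fourier transform of a distribution supported in $\Omega$.

By duality, the endpoint estimate with $p'=P$ reads
\begin{equation}\label{eq:ext}
\|\widehat{f\mu}\|_P\le C\|f\|_{L^{1/\gamma}(\mu)},\qquad\gamma:=1-b/P.
\end{equation}
It is invariant under $\mu\mapsto\vr^{-s}T_{x,\vr}\mu$ and passes to weak* limits, see \cite[Lemma 2.6]{DM}. Given $P\ge4$ and a parameter $0<b_1\le P/2$, we define $b_*,r_*,r$ by
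\[
b_*:=\log_2\frac1{c_P},\qquad\frac1{r_*}:=1-\frac{b_*}P,\qquad\frac1r:=1-\frac{b_1}P.
\]
Note that $b_*\to\infty$ as $P\to\infty$. Wallis' identity $c_Pc_{P+1}=\frac2{\pi(P+1)}$ gives
\begin{equation}\label{eq:wallis}
4^{b_*}\le2P.
\end{equation}

A pair $(\mu,E)$ is \emph{admissible} if $E$ is compact, $\mu$ is concentrated on $E$, $\mu(B(x,\vr))\le C\vr^s$ for all balls, and for $\vr'\le\vr$ the $\vr'$-separated subsets of $E\cap B(x,\vr)$ have at most $C(\vr/\vr')^s$ points. A compactly supported AD-regular measure and its support form an admissible pair.

\subsection{Preliminary facts}
The first lemma is a variant of the theorem of \cite{DM} for closed supports.

\begin{lemma}[Unrectifiability of the support]\label{lem:knapp}
Suppose that $\nu$ admits endpoint restriction and that $\nu(B(x,\vr))\ge c\vr^s$ for $x\in\spt\nu$ and $\vr\le1$. Then $\spt\nu$ is $1$-purely unrectifiable.
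\end{lemma}

\begin{proof}
Testing the estimate on affine images of a fixed Schwartz function gives $\nu(T)\le C|T|^{s/d}$ for every rectangular box $T$. If the conclusion fails, $\spt\nu$ meets a $C^1$ curve in positive length. Fix $\delta>0$. Near a density point, for small $\vr$, there is a box with sides comparable to $\vr,\delta\vr,\dots,\delta\vr$ containing $\gtrsim1/\delta$ disjoint balls of radius $\delta\vr$ centred on $\spt\nu$. Hence $\delta^{s-1}\lesssim\delta^{s-s/d}$, which is false for small $\delta$.
\end{proof}

We say that $E$ \emph{has holes} if there is $\lambda>0$ such that, for all $x,y\in E$, some point of the segment $[x,y]$ has distance at least $\lambda|x-y|$ from $E$. For $0<\eta\le1$ we call $E$ an \emph{$\eta$-snowflake} if $|x-y|^{1+\eta}$ is comparable to a metric on $E$. The next fact is contained in \cite{TW}, and we recall its proof.

\begin{lemma}[Holes and snowflakes]\label{lem:snow}
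A set with holes is an $\eta$-snowflake for some $\eta$.
\end{lemma}

\begin{proof}
Choose $\eta$ with $2^\eta\le\sqrt{1+\lambda^2}$. It suffices to show that every chain $x=x_0,\dots,x_k=y$ in $E$ satisfies $\sum|x_i-x_{i-1}|^{1+\eta}\ge(\lambda|x-y|/2)^{1+\eta}$, since the infimum over chains is then the required metric. We use induction on $k$ and normalize $|x-y|=1$. The claim is clear if some step has length at least $\lambda/2$. Otherwise some $x_i$ projects onto the line through $x,y$ within $\lambda/2$ of the centre of the hole, and so has distance at least $\lambda/2$ from that line. Then $|x-x_i|+|x_i-y|\ge\sqrt{1+\lambda^2}$, whence $|x-x_i|^{1+\eta}+|x_i-y|^{1+\eta}\ge1$. Now split the chain at $x_i$.
\end{proof}

We need a form of the Lov\'asz local lemma, in the spirit of \cite{bern}.

\begin{lemma}[Local lemma]\label{lem:local}
Consider countably many independent finite-valued random variables $\omega_\iota$ and countably many events $\cB$. Suppose that each $\cB$ is determined by the variables in a finite nonempty index set $I_\cB$. Suppose also that, for some $I'_\cB\subset I_\cB$, its probability conditional on the variables outside $I_\cB'$ is always at most $\pi_\cB$. If there are $\vartheta_\iota\in(0,1)$ such that
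\[
\sum_{\cB:\,\iota\in I_\cB}\pi_\cB\prod_{\iota'\in I'_\cB}(1-\vartheta_{\iota'})^{-1}\le\vartheta_\iota\qquad\text{for all }\iota,
\]
then some outcome avoids all the events.
\end{lemma}

\begin{proof}
For finite $J$ let $G_J$ be the event that no $\cB$ with $I_\cB\subset J$ occurs. We show by induction on $|J|$ that $\PP(G_J)\ge(1-\vartheta_\iota)\PP(G_{J'})$, where $\iota\in J$ and $J'=J\setminus\{\iota\}$. Indeed $G_{J'}\setminus G_J$ is covered by the events $\cB\cap G_{J'\setminus I'_\cB}$ with $\iota\in I_\cB$, and by induction
\[
\PP(\cB\cap G_{J'\setminus I'_\cB})\le\pi_\cB\PP(G_{J'\setminus I'_\cB})\le\pi_\cB\prod_{\iota'\in I'_\cB}(1-\vartheta_{\iota'})^{-1}\,\PP(G_{J'}).
\]
Thus every $G_J$ is nonempty, and compactness concludes the proof.
\end{proof}

Let $\Gamma_j:=(\Z/2^j\Z)^d$, $j\ge2$. For an integer $t\ge1$ let $\cU_{j,t}$ be the family of all sets of one of the two forms
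\[
\Big\{\sum_{l\le t}n_l\lambda_l:\ |n_l|\le j\Big\},\qquad
\Big\{u=\sum_{l\le t}n_l\lambda_l:\ |n_l|\le1,\ \Big|\sum_{l\le t}e(\xi_l\cdot u/2^j)\Big|\ge k\Big\},
\]
where $\lambda_l,\xi_l\in\Gamma_j$, $k\in\{1,\dots,t\}$, and the $n_l$ range over integers. Then $|\cU_{j,t}|\le2^{3djt}$. The following sampling argument is of the type used in the theory of $\Lambda(p)$ sets \cite{bourgain}.

\begin{lemma}[Covering large spectra]\label{lem:spectra}
Let $X\subset\Gamma_j$ have density $\Delta>0$, let $g_X(u):=|X|^{-1}\sum_{\xi\in X}e(\xi\cdot u/2^j)$, and let $0<\kappa\le1$. Then $\{|g_X|\ge\kappa\}$ is contained in some $U\in\cU_{j,t}$ with $t\le C\kappa^{-4}\log(2/\Delta)$ and $|U|\le4\kappa^{-2}/\Delta$.
\end{lemma}

\begin{proof}
By Chang's theorem (\cite{chang}, \cite[Lemma 4.36]{TV}), the set $\{|g_X|\ge\kappa\}$ lies in the $\{-1,0,1\}$-span of at most $C\kappa^{-2}\log(2/\Delta)$ elements. Take $t=\lceil C'\kappa^{-4}\log(2/\Delta)\rceil$, pad the generators with zeros, and sample $\xi_1,\dots,\xi_t$ independently from $X$. By Hoeffding's inequality, with positive probability $t^{-1}\sum_le(\xi_l\cdot u/2^j)$ is within $\kappa/8$ of $g_X(u)$ on the whole span. Choosing $k/t\in[\frac58\kappa,\frac78\kappa]$ we get $\{|g_X|\ge\kappa\}\subset U\subset\{|g_X|\ge\kappa/2\}$. Finally $\sum_u|g_X(u)|^2=1/\Delta$.
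\end{proof}

\subsection{Inequalities for finitely many frequencies}
Let $P\ge4$ and, for $x,y\ge0$, put $\cN(x,y):=(\int_0^1|x+ye(t)|^Pdt)^{1/P}$. The one-dimensional case of \cite[Theorem 1]{CKS} states that
\begin{equation}\label{eq:CKS}
\cN(x,y)^{r_*}\le x^{r_*}+y^{r_*}.
\end{equation}
There is room in this inequality when $y$ is small.

\begin{lemma}[Unbalanced two-point inequality]\label{lem:two}
If $b_*\ge10$ and $0\le y\le0.204\,x$, then $\cN(x,y)^{r_*}\le x^{r_*}+2(y/2)^{r_*}$.
\end{lemma}

\begin{proof}
Normalize $(x,y)=(1-w,w)$, so that $w\le0.17$. Put $Y:=2P$. By \eqref{eq:wallis}, $Y\ge4^{b_*}\ge2^{20}$ and $b_*/P\le10^{-4}$.

If $w\le Y^{-4}$, then $t:=y/x\le2Y^{-4}$, and
\[
\cN(1,t)^P=\sum_{k\ge0}\binom{P/2}{k}^2t^{2k}\le1+P^2t^2\le1+\tfrac12t^{5/4}\le\big(1+2(t/2)^{r_*}\big)^{P/r_*}.
\]

Let now $w\ge Y^{-4}$, and let $H(w)$ be the entropy in bits of the vector $(1-w,\frac w2,\frac w2)$. By Jensen's inequality $(x^{r_*}+2(y/2)^{r_*})^{P/r_*}\ge2^{-b_*H}\ge Y^{-H/2}$. On the other hand, since $(1-v)^{P/2}\le(1+Pv/2)^{-1}$,
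\[
\cN(x,y)^P=\int_0^1\big(1-4w(1-w)\sin^2\pi t\big)^{P/2}dt\le\big(1+Yw(1-w)\big)^{-1/2}.
\]
It is thus enough to prove $Y^H\le1+Yw(1-w)$. If $w\le Y^{-1/2}$, then $H\le w\log_2(2e/w)\le5w\log_2Y$, so $H\log Y\le3.5\,w(\log_2Y)^2<\frac32$. Hence $Y^H\le1+3H\log Y\le1+Yw/2$. For larger $w$ we use that $H(w)$ and $w(1-w)$ are increasing, and that $Y\ge2^{20}$:
\[
\begin{array}{c|ccc}
w\in&[Y^{-1/2},\,1/64]&[1/64,\,1/8]&[1/8,\,0.17]\\\hline
H(w)\le&0.14&0.67&0.83\\
\log_Y(Yw(1-w))\ge&0.45&0.69&0.84
\end{array}
\]
This covers all cases.
\end{proof}

\begin{lemma}[Characters with few relations]\label{lem:char}
Let $\chi_1,\dots,\chi_k$ be nontrivial characters of a torus, and let $\rk I$ be the rank over $\Q$ of $(\chi_i)_{i\in I}$. The inequality
\begin{equation}\label{eq:char}
\Big\|\sum a_i\chi_i\Big\|_P\le\|a\|_r\qquad(a\in\mathbb C^k)
\end{equation}
holds in each of the following cases.
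\begin{enumerate}
\item[(i)] Every pair has rank $2$, there is an integer $A$ with $|I|\le A\rk I$ for all $I$, and $b_*\ge b_1(1+m^2\log m)$, where $m=2A$.
\item[(ii)] $|I|-\rk I<(|I|-1)/10$ whenever $|I|\ge2$, and $b_1=b_*\ge10$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\chi$ is outside the rational span of the characters occurring in a polynomial $F$, then $\chi$ is uniformly distributed and independent of $F$. In this situation
\begin{equation}\label{eq:hanner}
\|F+a\chi\|_P\le\cN(\|F\|_P,|a|).
\end{equation}
This is Hanner's concavity argument \cite{hanner}. Let $W=\cN^P$. Green's formula, applied in both variables, shows that $W_{xy}\ge0$, because the bi-Laplacian of $|z|^P$ is nonnegative. By homogeneity $xW_{xx}-(P-1)W_x=-yW_{xy}\le0$. So $u\mapsto W(u^{1/P},y)$ is concave, and Jensen's inequality gives \eqref{eq:hanner}. By subharmonicity $\cN$ is nondecreasing in each variable.

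We also use Horn's theorem \cite{horn}: a finite family of vectors splits into $m$ independent families if $|I|\le m\rk I$ for all $I$. Assume $|a_1|\ge|a_2|\ge\cdots$.

(i) Normalize $\|a\|_r=1$ and put $u=|a_1|^r$. Modulo $\chi_1$, a nonempty $I\subset\{2,\dots,k\}$ has rank $\rk(I\cup\{1\})-1\ge|I|/m$. So $\{2,\dots,k\}$ splits into sets $I_1,\dots,I_m$ which are independent modulo $\chi_1$. Let $N_l=\|a|_{I_l}\|_{r_*}$ and $N=\sum N_l$; we may assume $N>0$. The polynomial $\sum a_i\chi_i$ is a convex combination of the polynomials $a_1\chi_1+\frac N{N_l}\sum_{I_l}a_i\chi_i$ with $N_l>0$. By \eqref{eq:hanner} and \eqref{eq:CKS},
\[
\Big\|\sum a_i\chi_i\Big\|_P^{r_*}\le|a_1|^{r_*}+N^{r_*}\le u+N^{r_*}.
\]
H\"older's inequality gives both $N\le m^{b_1/P}(1-u)^{1/r}$ and $N\le m^{b_*/P}u^{1/r-1/r_*}(1-u)^{1/r_*}$. That is,
\[
N\le(1-u)^{1/r_*}\min\big\{m^{b_1}(1-u)^{b_*-b_1},\ m^{b_*}u^{b_*-b_1}\big\}^{1/P}.
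\]
The first entry is at most $1$ if $u\ge m^{-2}$, and the second if $u\le m^{-2}$. This proves \eqref{eq:char}.

(ii) Any eleven of the characters are independent, so by \eqref{eq:hanner} and \eqref{eq:CKS} we may assume $k>10$. Modulo $\chi_1,\dots,\chi_{10}$, the rank of a nonempty $I\subset\{11,\dots,k\}$ falls short of $|I|$ by an integer smaller than $(|I|+9)/10$, hence by at most $|I|/2$. So $\{11,\dots,k\}$ splits into two sets $I_1,I_2$ which are independent modulo the first ten characters. Put $F_l=\sum_{i\le10}a_i\chi_i+2\sum_{I_l}a_i\chi_i$. We claim that
\[
\|F_l\|_P^{r}\le\sum_{i\le10}|a_i|^{r}+2\sum_{I_l}|a_i|^{r}.
\]
Add the terms one at a time using \eqref{eq:hanner}. For the first ten apply \eqref{eq:CKS}. When $2a_i\chi_i$ is added, the current bound $x$ for the norm satisfies $2|a_i|\le2\cdot10^{-1/r}x\le0.204\,x$, so Lemma \ref{lem:two} applies. This proves the claim. Since $\sum a_i\chi_i=\frac12(F_1+F_2)$, convexity gives \eqref{eq:char}.
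\end{proof}

\begin{lemma}[Transference]\label{lem:transfer}
Let $x_1^n,\dots,x_k^n\in\R^d$ and $\vr_n>0$. Suppose that for each $c\in\Z^k$ with $\sum c_i=0$ the sequence $\vr_n^{-1}|\sum c_ix_i^n|$ is bounded or tends to infinity. Let $\Lambda$ be the group of those $c$ of sum zero for which it is bounded. Suppose that \eqref{eq:char} holds for the images $\chi_i$ of the basis vectors in the free group $\Z^k/\Lambda$. Then, uniformly over $F_i\in L^P(\R^d)$ with spectrum in $B(x_i^n,\vr_n)$,
\[
\Big\|\sum F_i\Big\|_P\le(1+o(1))\Big(\sum\|F_i\|_P^r\Big)^{1/r}.
\]
\end{lemma}

\begin{proof}
Rescale so that $\vr_n=1$. Let $h$ be uniform in $B(0,t_n)$ and let $z$ be independent and uniform on the unit circle. If $t_n\to0$ slowly enough, a comparison of Fourier coefficients shows that $(ze(x_i^n\cdot h))_i$ converges in law to $(\chi_i)_i$. Hence $\mathbb E|\sum a_ie(x_i^n\cdot h)|^P\le(1+o(1))\|a\|_r^P$, uniformly in $a$. Bernstein's inequality gives $\|F_i(\cdot+h)-e(x_i^n\cdot h)F_i\|_P\le Ct_n\|F_i\|_P$. Now take $a_i=F_i(\xi)$, integrate in $\xi$, and use Minkowski's inequality.
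\end{proof}

Given $P$ and $b_1$, we say that $E$ \emph{decouples $K$ balls} if there is $G\ge1$ such that
\begin{equation}\label{eq:dec}
\Big\|\sum_{i\le k}F_i\Big\|_P\le2\Big(\sum_{i\le k}\|F_i\|_P^r\Big)^{1/r}
\end{equation}
whenever $k\le K$ and $F_i$ has spectrum in $B(x_i,\vr_i)$, where $x_i\in E$ and $0<G\vr_i\le|x_i-x_l|$ for all $l\ne i$.

\subsection{Pseudorandom measures}
Put $\beta:=\min\{s,1\}/10$ and $P_0:=51b$. Fix a negative power of two $\eps$ with
\begin{equation}\label{eq:eps}
2\eps d/\beta\le\min\{b-1,\tfrac12\},
\end{equation}
and put $b_0:=b+(b-1)\eps/2$. Write $E_{x,\vr}:=T_{x,\vr}(E)\cap B(0,1)$ for $x\in E$ and $0<\vr\le\frac12$. An admissible pair $(\mu,E)$ with $\diam E\le\frac12$ is \emph{$A$-pseudorandom} if there are constants $C,R_*$ such that the following hold for all such $x,\vr$.

\begin{enumerate}
\item[(R1)] There is a measure $\tilde\mu\ge(\vr^{-s}T_{x,\vr}\mu)\llcorner B(0,1)$ whose Fourier transform is bounded by $C(1+|\xi|)^{-\beta}$.
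\item[(R2)] Let $R\ge R_*$ and $R^{-(1-\eps)s}\le w\le1$. Let $\sigma$ be a complex measure on $E_{x,\vr}$ of total variation at most $1$ such that
\[
|\sigma|(B(y,R^{-1}))\le w,\qquad|\sigma|(B(y,R^{-\theta}))\le w^{\theta/4}
\]
for all $y$ and all $\theta\in[\eps/4,1]$. Then $\int_{B(0,R)}|\hat\sigma|^{P_0}\le AR^dw^{b_0}$.
\item[(R3)] If distinct points $y_1,\dots,y_k$ are limits of points $y_i^n\in E_{x_n,\vr_n}$, then the vectors $(y_i,1)\in\R^{d+1}$ have rank at least $k/A$ over $\Q$.
\end{enumerate}

\begin{proposition}[Pseudorandom perturbations]\label{prop:random}
There is an integer $A=A(s,d,\eta)$ with the following property. Let $(\mu,E)$ be admissible, where $E$ is an $\eta$-snowflake with $\diam E\le\frac14$, and let $\zeta>0$. Then $(\Phi_\#\mu,\Phi(E))$ is $A$-pseudorandom for some $\Phi:\R^d\to\R^d$ with $\Lip(\Phi-\id)\le\min\{\zeta,\frac12\}$.
\end{proposition}

It will be important that $A$ depends neither on $\zeta$ nor on the admissibility and snowflake constants.

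\begin{proof}
In Steps 1--3 the constants $C$ may depend on all the data.

\emph{Step 1: the random map.} For $m\ge0$ let $N_m$ be a maximal $2^{-m}$-separated subset of $E$, and partition $E$ into Borel cells $V_{m,v}\subset B(v,2^{-m})$, $v\in N_m$. Let $\mathsf d$ be a metric on $E$ comparable to $|x-y|^{1+\eta}$, and put
\[
\phi_{m,v}(x):=\big(1-2^{m(1+\eta)}\mathsf d(x,E\cap B(v,2^{-m}))\big)_+.
\]
This function equals $1$ on $V_{m,v}$, vanishes outside $B(v,C2^{-m})$, and satisfies
\begin{equation}\label{eq:flat}
|\phi_{m,v}(x)-\phi_{m,v}(y)|\le C\min\{1,(2^m|x-y|)^{1+\eta}\}.
\end{equation}
Call $v,v'\in N_m$ \emph{distant} if $|v-v'|\ge C_12^{-m}$, with $C_1$ so large that $\phi_{m,v}$ then vanishes on $V_{m,v'}$. Each $v$ is distant from all but $C$ points of $N_m$. Let the \emph{digits} $\omega_{m,v,\ell}$, $\ell\ge1$, be independent and uniform in $\{0,1\}^d$, and set
\[
\Phi(x):=x+\zeta_0\sum_{m,v,\ell}2^{-m-\ell}\omega_{m,v,\ell}\,\phi_{m,v}(x),\qquad x\in E.
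\]
Let $\Phi_{<n}$ be the same expression with the sum restricted to $m<n$. By \eqref{eq:flat} and bounded overlap we can fix $\zeta_0>0$ so that, for all values of the digits, $\Lip(\Phi-\id)\le\min\{\zeta,\frac12\}$ and $|\Phi-\Phi_{<n}|\le2^{-n}$. We extend $\Phi-\id$ to $\R^d$ by Kirszbraun's theorem.

For $z\in N_n$ put $B:=E\cap B(z,2^{1-n})$ and $\Psi:=2^n(\Phi-\Phi_{<n}(z))$, so that $\Psi(B)\subset B(0,4)$. The \emph{label} of a cube $2^{-j}(u+[0,1)^d)$, $u\in\Z^d$, is the class of $u$ in $\Gamma_j$. Define constants depending only on $s,d,\eta$ by
\begin{gather*}
L:=\lceil3/\eta\rceil,\qquad\alpha:=\frac{(d-s)\eps}{4(d+2)},\qquad A_1:=\frac{2dL}\alpha,\\
A_2:=2dL+LA_1+3,\qquad A_0:=\lceil(3d+1+A_2)/\alpha\rceil.
\end{gather*}
We will find $j_0$ and a choice of digits such that the following hold for all $n,z$ and all $j\ge j_0$.
\begin{enumerate}
\item[(a)] $|2^{ns}\int_Be(\xi\cdot\Psi)\,d\mu|\le C2^{-\beta j}$ for $2^{j-1}\le|\xi|\le2^j$.
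\item[(b)] For all integers $0\le i\le\frac34j$, $t\ge1$ and all $U\in\cU_{j,t}$, there are $A_0t$ balls of radius $2^{-i}$ outside which $\Psi(B)$ meets at most $2^{-(d-s)(j-i-\eps j/4)}|U|$ cubes with label in $U$.
\end{enumerate}

\emph{Step 2: a fixed triple $(n,z,j)$, with $j$ large.} Let $I$ be the set of indices $(m,v,\ell)$ such that $|m-n|\le Lj$, $\ell\le Lj$ and $\phi_{m,v}\not\equiv0$ on $B$. Then $|I|\le2^{2dLj}$, and for given $j$ each index belongs to at most $2^{2dLj}$ such sets. Let $\Psi_j$ be obtained from $\Psi$ by setting all digits outside $I$ to zero. Using \eqref{eq:flat} for $m<n-Lj$, we get
\[
|\Psi-\Psi_j|\le C2^{-\eta Lj}\le2^{-2j}\qquad\text{on }B.
\]
Call the digits in $I':=\{(m,v,\ell)\in I:\ell>\alpha j\}$ \emph{free}. For $n\le m\le n+j$, the free digits of $(m,v)$ translate $\Psi_j(V_{m,v}\cap B)$ rigidly. The translation is uniformly distributed on a grid of mesh $\zeta_02^{n-m-Lj}$ which fills a cube of side comparable to $\zeta_02^{n-m-\alpha j}$. These digits do not move cells distant from $v$.

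For (a) take $m=n+\lfloor j/2\rfloor$ and split $N_m$ into $C$ classes of mutually distant points. Fix a class and condition on everything except its free digits. The integrals $2^{ns}\int_{V_{m,v}\cap B}e(\xi\cdot\Psi_j)d\mu$ in this class are then independent. They are bounded by masses of size at most $C2^{-sj/2}$ and of sum at most $C$. Summing a geometric series, their total expectation is $O(2^{-j/4})$. By Hoeffding's inequality their sum deviates from its mean by $2^{-sj/8}$ with probability at most $4\exp(-2^{sj/4}/C)$. Let $\cB'$ be the event that $|2^{ns}\int_Be(\xi\cdot\Psi_j)d\mu|>2^{-\beta j}$ for some $\xi$ in a fixed $2^{-j}$-net of the annulus. Given the digits which are not free, $\cB'$ has probability at most $\frac122^{-A_2j}$. Outside $\cB'$, (a) holds.

For (b) fix $i,t$ and $U\ne\emptyset$, and take $m=n+i+i_0$, where $i_0$ is a large constant. Let $Z$ be a maximal $2^{-n-j}$-separated subset of $B$. Let $X_v$ count the pairs $(x,Q)$ such that $x\in Z\cap V_{m,v}$ and $Q$ is a cube with label in $U$ within distance $2^{1-j}$ of $\Psi_j(x)$.

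Condition on everything except the free digits of level $m$. The cubes that can contribute to $X_v$ then lie in a fixed ball of radius $C2^{-i}$. These balls have bounded overlap, since $2^{-n}\Psi_j$ is $2$-bi-Lipschitz. So the numbers $u_v$ of cubes with label in $U$ in these balls satisfy $\sum u_v\le C|U|$. Moreover $|Z\cap V_{m,v}|\le C2^{s(j-i)}$. Hence the expectation of $X_v$ over the free digits of $(m,v)$, whatever the other digits of level $m$, is at most $x_v:=C2^{d\alpha j-(d-s)(j-i)}u_v$, and
\[
\sum_vx_v\le\bar x:=C2^{d\alpha j-(d-s)(j-i)}|U|.
\]
For mutually distant $v_1,\dots,v_k$ the variables $X_{v_l}$ are independent, given all digits except their own free ones. By Markov's inequality, the probability that there are $k$ mutually distant $v$ with $X_v>3\cdot2^{\alpha j}\bar x/k$ is therefore at most
\[
\frac1{k!}\Big(\frac k{3\cdot2^{\alpha j}}\Big)^k\le2^{-\alpha jk}.
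\]
Let $\cB''$ be the event that this happens for some $i,t,U$ and some $k>A_0t$. Given the digits which are not free, it has probability at most $\sum_{t\ge1}j2^{3djt-\alpha jA_0t}\le\frac122^{-A_2j}$.

Suppose that $\cB''$ does not occur. Choose successively $v_k$ maximizing $X_v$ among the points distant from $v_1,\dots,v_{k-1}$. Then $X_{v_k}\le3\cdot2^{\alpha j}\bar x/k$ for $k>A_0t$. At most $C2^{dj}$ cells meet $B$. So the sum of $X_v$ over all $v$ distant from the first $A_0t$ chosen points is at most
\[
Cj2^{\alpha j}\bar x\le2^{-(d-s)(j-i-\eps j/4)}|U|.
\]
If $i_0$ is large, the images of the other cells, together with their $2^{1-j}$-neighbourhoods, lie in $A_0t$ balls of radius $2^{-i}$. Every point of $\Psi(B)$ is within $2^{1-j}$ of $\Psi_j(Z)$, so (b) follows.

\emph{Step 3: all triples.} Apply Lemma \ref{lem:local} to the events $\cB'\cup\cB''$, with the index sets $I,I'$, the bounds $\pi=2^{-A_2j}$ and the weights $\vartheta_{m,v,\ell}=2^{-A_1\ell}$. We have $\sum_{I'}\vartheta\le2^{2dLj-A_1\alpha j}=1$, so $\prod_{I'}(1-\vartheta)^{-1}\le4$. The hypothesis of the lemma holds because
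\[
4\sum_{j\ge\ell/L}2^{2dLj-A_2j}\le2^{-A_1\ell}.
\]
We fix digits for which (a) and (b) always hold.

\emph{Step 4: verification of} (R1)--(R3). Let $x\in E$ and $\vr\le\frac12$. Choose $n$ with $2\vr\le2^{-n}<4\vr$, and $z\in N_n$ within $2^{-n}$ of $x$. Then $\Phi(E)_{\Phi(x),\vr}$ is contained in the image of $\Psi(B)$ under a homothety of ratio in $[2,4)$. So (R1) follows from (a), and for the rest we may work on $\Psi(B)$ at the cost of dimensional constants. From now on $C$ depends only on $s,d,\eta$.

For (R2) let $R_*=2^{j_0}$ and $2^{j-1}<R\le2^j$. We may assume $w<1$. On each cube $Q=2^{-j}(u_Q+[0,1)^d)$ expand $y\mapsto e(\xi\cdot y)$ in a Taylor series about the corner. This reduces the estimate to sums
\[
F(\xi)=\sum_Qa_Qe(\xi\cdot u_Q/2^j),\qquad|a_Q|\le|\sigma|(Q).
\]
The fractional part of $\xi$ can be absorbed in the $a_Q$, so it is enough to bound the mean of $|F|^{P_0}$ over $\Gamma_j$ by $Cw^{b_0}$. As $|F|\le1$, this follows once we show that the density $\Delta$ of $\{|F|>\kappa\}$ in $\Gamma_j$ satisfies
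\begin{equation}\label{eq:level}
\Delta\le C\kappa^{-50b}w^{b_0},\qquad0<\kappa\le1.
\end{equation}
Write $\kappa=w^a$. Since $b_0\le\frac54b$, \eqref{eq:level} is trivial for $a\ge\frac1{40}$. So let $a<\frac1{40}$ and $\Delta>0$.

On a set $X$ of density at least $\Delta/4$, a fixed unimodular multiple of $F$ has real part at least $\kappa/2$. Thus $\sum|a_Q||g_X(u_Q)|\ge\kappa/2$, and the cubes with $|g_X(u_Q)|\ge\kappa/4$ have total $|\sigma|$-measure at least $\kappa/4$. By Lemma \ref{lem:spectra} their labels lie in some $U\in\cU_{j,t}$, with $t\le C\kappa^{-4}\log(8/\Delta)$ and $|U|\le C\kappa^{-2}/\Delta$. Apply (b) with $i=\lceil\theta j\rceil$, where $\theta=20a+\eps/4$. The assumptions on $\sigma$ give
\begin{align*}
\kappa&\le Ctw^{\theta/4}+CwR^{-(d-s)(1-20a-\eps/2)}|U|\\
&\le C\kappa w^{\eps/16}\log(8/\Delta)+C\kappa^{-2-40(b-1)}w^{b_0}/\Delta.
\end{align*}
Here we used $R^{-(d-s)}\le w^{(b-1)/(1-\eps)}$ and $\frac{1-20a-\eps/2}{1-\eps}\ge1+\frac\eps2-40a$. Hence either $\Delta\le8\exp(-w^{-\eps/16}/C)$ or $\Delta\le C\kappa^{-40b}w^{b_0}$. Both imply \eqref{eq:level}.

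For (R3) we may assume, after passing to a subsequence, that the $y_l$ are limits of points of sets $\Psi(B)$. Let $t_0$ be the rank of the vectors $(y_l,1)$. The $y_l$ are integer combinations of some $g_1,\dots,g_{t_0}\in\R^d$. For large $j$ choose one set $\Psi(B)$ containing points $y_l'$ with $|y_l'-y_l|\le2^{-j}$. The labels of their cubes are bounded integer combinations of the vectors $\lfloor2^jg_i\rfloor$ and of the coordinate vectors. So they lie in some $U\in\cU_{j,t}$ with $t=t_0+d$ and $|U|\le(2j+1)^t$. For $i=\lfloor j/2\rfloor$ the bound in (b) is less than $1$. Hence $A_0t$ balls of radius $2^{-i}$ cover all the $y'_l$, and $k\le A_0(d+1)t_0$.
\end{proof}

The next proposition is the core of the argument.

\begin{proposition}[From finitely many balls to the endpoint]\label{prop:criterion}
Let $P\ge55b$ and $b<b_1\le P/2$. There is $K=K(s,d,P,b_1,A)$ with the following property. If $(\mu,E)$ is $A$-pseudorandom and $E$ decouples $K$ balls, then $R_\mu(p\to\frac sdp')$ holds whenever $P<p'<\infty$.
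\end{proposition}

\begin{proof}
By the off-diagonal Marcinkiewicz theorem and the trivial $L^1\to L^\infty$ bound, it suffices to prove $\|\widehat{f\mu}\|_P\le C\|f\|_{L^1(\mu)}^\gamma$ for $|f|\le1$. Fix a Schwartz function $\psi$ with $\psi(0)=1$ and spectrum in $B(0,1)$. For $\delta>0$ put
\[
\cE f:=\psi(\delta\,\cdot)\widehat{f\mu},\qquad S:=\sup_{|f|\le1}\frac{\|\cE f\|_P}{\|f\|^\gamma_{L^1(\mu)}}.
\]
By Fatou's lemma it is enough to bound $S$ independently of $\delta$. We will reach a contradiction when $S$ is large.

Since $\|\cE f\|_P\le C\delta^{-d/P}\|f\|_{L^1(\mu)}$, the number $S$ is finite, and the $L^1$ norms along a maximizing sequence stay away from zero. On the unit ball of $L^\infty(\mu)$ the numerator is weak* continuous and the denominator is weak* lower semicontinuous. So there is a maximizer $f$. For Borel sets $Y\subset E$ put
\[
m:=\|f\|_{L^1(\mu)},\qquad\nu:=|f|\mu/m,\qquad F_Y:=\cE(f\1_Y)/(Sm^\gamma).
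\]
The spectrum of $F_Y$ lies in the closed $\delta$-neighbourhood of $Y$, and
\begin{equation}\label{eq:key}
\gamma\,\nu(Y)\le\|F_Y\|_P\le\nu(Y)^\gamma.
\end{equation}
The upper bound is the definition of $S$. The lower bound follows from $1\le\|F_Y\|_P+(1-\nu(Y))^\gamma$. Moreover $S\le C\delta^{-d/P}m^{b/P}$, and so
\begin{equation}\label{eq:tiny}
\nu(B(x,t\delta))\le Ct^sS^{-P/b}\qquad\text{for all }x\text{ and }t>0.
\end{equation}

The numbers $\tau_2$ below may depend on $s,d,P,A$, but not otherwise on $(\mu,E)$. The meaning of ``$S$ large'' may depend on everything except $\delta$, $x_0$ and $\vr$.

\medskip
\emph{Step 1: for every $\tau_1>0$ there is $\tau_2\in(0,\frac12)$ such that, for every $G_1\ge1$ and $S$ large,
\[
Y:=\{x\in E\cap B(x_0,\vr):\ \nu(B(x,\vr/G_1))<\tau_2\}
\]
satisfies $\nu(Y)\le\tau_1$ for all $x_0\in E$ and $\vr\le\frac12$.}

Replace $\mu$ by $\vr^{-s}T_{x_0,\vr}\mu$ and $\delta$ by $\delta/\vr$. This preserves $S$, \eqref{eq:key} and \eqref{eq:tiny}, and makes $Y$ a subset of $E_{x_0,\vr}$. Let $2^{-l}=\eps/4$ and $G':=\max\{\sqrt dG_1,R_*,2\}$. By \eqref{eq:tiny} we may assume that $1/\delta\ge(G')^{2^l}$. We can then find $N\ge l$ and scales
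\[
R_k=R_0^{2^k},\quad0\le k\le N,\qquad G'\le R_0<(G')^2,\qquad R_N=1/\delta.
\]
Let $Q_k(x)$ be the dyadic cube containing $x$ with side in $(\frac1{2R_k},\frac1{R_k}]$. For $x\in Y$ we have $\nu(Q_k(x))<\tau_2$. Discarding a null set, define $D_k=D_k(x)$ by $\nu(Q_k(x))=R_k^{-D_k}$. Call $k\in[l,N]$ \emph{good} for $x$ if
\[
D_k\le(1-\eps)s\qquad\text{and}\qquad D_k\le2D_i\quad\text{for }k-l\le i<k.
\]
For $i<l$ we have $D_i\ge1/\log_2R_l$. By induction, as long as no index up to $i$ is good,
\begin{equation}\label{eq:growth}
D_i\ge\min\big\{(1-\eps)s,\ 2^{\lfloor i/l\rfloor}/\log_2R_l\big\}.
\end{equation}

\emph{Points with a good index.} Here $C$ depends only on $s,d,P,A$. For integers $k,h$ let $Y_{k,h}$ be the set of $x\in Y$ whose first good index is $k$ and for which $w/2<\nu(Q_k(x))\le w:=2^{-h}$. If this set is nonempty, then $h+1>\log_2(1/\tau_2)$. Also \eqref{eq:growth} gives $h+1\ge D_{k-1}\log_2R_{k-1}\ge2^k/C$, so only $C\log(h+2)$ values of $k$ occur for each $h$.

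Put $R=R_k$. In each of the at most $2/w$ cubes $Q=Q_k(x)$, $x\in Y_{k,h}$, choose a point $z_Q\in Y_{k,h}$. Given $\theta\in[\eps/4,1]$, choose $i\in[k-l,k]$ with $\theta/2<2^{i-k}\le\theta$. A ball of radius $R^{-\theta}$ meets at most $5^d$ cubes of generation $i$. Since $k$ is good, $\nu(Q_i(x))\le w^{\theta/4}$ for $x\in Y_{k,h}$, and $w\ge R^{-(1-\eps)s}$. So (R2) applies to $\frac w{2\cdot5^d}\sum a_Q\delta_{z_Q}$ whenever $|a_Q|\le1$.

Give each $Q$ the mass $w$. We interpolate the resulting $L^\infty\to L^{P_0}$ bound with the trivial $L^1\to L^\infty$ bound. As $P/(P-P_0)\le P$, this yields, for all coefficients $a_Q$,
\begin{equation}\label{eq:disc}
\Big(R^{-d}\int_{B(0,R)}\Big|\sum a_Qe(z_Q\cdot\xi')\Big|^Pd\xi'\Big)^{1/P}\le Cw^{-1+b_0/P}\Big(w\sum|a_Q|^P\Big)^{1/P}.
\end{equation}
Write $F_{Y_{k,h}\cap Q}(\xi)=e(z_Q\cdot\xi)H_Q(\xi)$. Since $\delta\le1/R$, the function $H_Q$ has spectrum in $B(0,C/R)$. By Bernstein's inequality and \eqref{eq:key}, $\|\partial^{\mathbf n}H_Q\|_P\le(C/R)^{|\mathbf n|}w^\gamma$ for all multi-indices $\mathbf n$. Now expand
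\[
F_{Y_{k,h}}(\xi+\xi')=\sum_{\mathbf n}\frac{(\xi')^{\mathbf n}}{\mathbf n!}\sum_Qe(z_Q\cdot\xi)\,\partial^{\mathbf n}H_Q(\xi)\,e(z_Q\cdot\xi').
\]
Applying \eqref{eq:disc} in $\xi'$ and integrating in $\xi$, we get $\|F_{Y_{k,h}}\|_P\le Cw^{(b_0-b)/P}$. By \eqref{eq:key}, $\nu(Y_{k,h})\le C2^{-h(b_0-b)/P}$. The sum over $k,h$ is at most $\tau_1/2$ if $\tau_2$ is small enough, independently of $G_1$.

\emph{Points with no good index.} Let $Y'$ be the set of these points, and let $\sigma:=f\1_{Y'}\mu/m$. Now $C'$ may also depend on $G_1$, $\tau_1$ and the original pair $(\mu,E)$, but not on $\delta,x_0,\vr$. Since $\nu(Y)\le C'/m$, we may assume $m\le C'$.

By \eqref{eq:growth}, $|\sigma|(Q)\le C'R_i^{-(1-\eps)s}$ for all cubes $Q$ of generation $i\le N$. So for $l\le k\le N$, (R2) applies to every modulation of $\sigma/C'$, with $R=R_k$ and $w=R_k^{-(1-\eps)s}$. Note that $R_k^dw^b=R_k^{\eps d}$. Since $R_{k+1}=R_k^2$, we obtain
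\begin{equation}\label{eq:loc}
\int_{B(\xi_0,R)}|\hat\sigma|^{P_0}\le C'R^{2\eps d}\qquad\text{for all }\xi_0\text{ and }1\le R\le1/\delta.
\end{equation}
We remove the loss using Fourier decay, as in \cite{tao,LW}. Let $X$ be the part of $\{|\hat\sigma|>\kappa\}$ inside a ball of radius $1/\delta$, where $0<\kappa\le1$. For a suitable $g$ with $|g|=\1_X$ we have $\kappa|X|\le\int|\hat g|\,d|\sigma|$. Since $|\sigma|\le\tilde\mu/m$, the Cauchy--Schwarz inequality, (R1) and \eqref{eq:loc} give, for every $R\ge1$,
\[
\kappa^2m|X|^2\le\int|\hat g|^2d\tilde\mu\le C'|X|\big(\kappa^{-P_0}R^{2\eps d}+R^{-\beta}|X|\big).
\]
Take $R$ to be a large multiple of $(\kappa^2m)^{-1/\beta}$. By \eqref{eq:eps}, $|X|\le C'\kappa^{-P_0-3}m^{-b}$. As $P\ge P_0+4$, the integral of $|\hat\sigma|^P$ over any ball of radius $1/\delta$ is at most $C'm^{-b}$. The decay of $\psi$ gives $\|\cE(f\1_{Y'})\|_P\le C'm^\gamma$. By \eqref{eq:key}, $\nu(Y')\le C'/S$. This completes Step 1.

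\medskip
Fix $\tau\in(0,1)$ with $2\tau^{(b_1-b)/P}<\gamma/4$, and let $\vr_\tau(x)$ be the least radius $\vr$ with $\nu(B(x,\vr))\ge\tau$.

\emph{Step 2: there is $\tau_2>0$ such that, for every $G_2\ge1$ and $S$ large,
\[
W:=\{x\in E:\ \nu(B(x,\vr_\tau(x)/G_2))\ge\tau_2\}
\]
satisfies $\nu(W)\ge\frac12$.}

Select disjoint balls $B(x_i,\vr_\tau(x_i))$, $x_i\in E$, each with radius at most twice the infimum of the radii still available. The process stops after at most $1/\tau$ steps. Each $x\in E$ satisfies $|x-x_i|\le3\vr_\tau(x)$, where $i$ is the index of the first selected ball meeting $B(x,\vr_\tau(x))$. Partition $E\setminus W$ into sets $Y_i$ according to this index.

For $8\delta\le2^{-n}\le\frac12$ let $Y_{i,n}:=\{x\in Y_i:2^{-n-1}<|x-x_i|\le2^{-n}\}$. Given $\tau_1$, take $\tau_2$ from Step 1. That step, with $G_1=6G_2$, gives $\nu(Y_{i,n})\le\tau_1$. The spectrum of $F_{Y_{i,n}}$ lies in $\{2^{-n-2}\le|x-x_i|\le2^{1-n}\}$. By \eqref{eq:key} and the Littlewood--Paley inequality,
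\[
\gamma\sum_n\nu(Y_{i,n})\le\Big\|\sum_nF_{Y_{i,n}}\Big\|_P\le C_{d,P}\Big(\sum_n\nu(Y_{i,n})^{2\gamma}\Big)^{1/2}\le C_{d,P}\,\tau_1^{\gamma-1/2}.
\]
Choose $\tau_1$ so that the right-hand side is at most $\gamma\tau/4$. The rest of $Y_i$ lies in $B(x_i,8\delta)$, and by \eqref{eq:tiny} it has measure at most $\tau/4$ for $S$ large. Summing over $i$ completes Step 2.

\medskip
\emph{Step 3: conclusion.} Put $K:=\lceil1/\tau_2\rceil$. Let $G$ be as in \eqref{eq:dec}, and take $G_2:=(10G)^K$. Let $x\in W$. Since $2^K\tau_2>1$, one of the radii $\vr(x)=(10G)^{-i}\vr_\tau(x)$, $1\le i\le K$, satisfies
\[
\nu(B(x,10G\vr(x)))\le2\nu(B(x,\vr(x))),\qquad\tau_2\le\nu(B(x,\vr(x)))<\tau.
\]
By \eqref{eq:tiny}, $\vr(x)\ge\delta$ for $S$ large. The $5r$-covering lemma gives disjoint balls $B(y_i,2G\vr(y_i))$, $y_i\in W$, whose fivefold dilates cover $W$. Put $B_i:=E\cap B(y_i,\vr(y_i))$. There are at most $K$ of these sets, and $\sum\nu(B_i)\ge\frac14$. The spectrum of $F_{B_i}$ lies in $B(y_i,2\vr(y_i))$, so \eqref{eq:key} and \eqref{eq:dec} give
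\[
\frac\gamma4\le\Big\|\sum F_{B_i}\Big\|_P\le2\Big(\sum\nu(B_i)^{\gamma r}\Big)^{1/r}\le2\tau^{\gamma-1/r}=2\tau^{(b_1-b)/P}.
\]
This contradicts the choice of $\tau$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:geom}}
Clearly (iii) implies (ii).

Assume (ii), and let $E_\infty=\lim T_{x_n,\vr_n}(E)$ be a weak tangent. Extend $\Phi$ to a Lipschitz map on $\R^d$. Along a subsequence, $\vr_n^{-s}T_{x_n,\vr_n}\mu$ converges to an AD-regular measure $\nu$ with support $E_\infty$. We may also assume that the maps $T_{\Phi(x_n),\vr_n}\circ\Phi\circ T_{x_n,\vr_n}^{-1}$ converge locally uniformly to a map $\Phi_\infty$, which is bi-Lipschitz on $E_\infty$. The measure $(\Phi_\infty)_\#\nu$ is a limit of rescalings of $\Phi_\#\mu$, so it admits endpoint restriction. By Lemma \ref{lem:knapp} the set $\Phi_\infty(E_\infty)$ is $1$-purely unrectifiable, and hence so is $E_\infty$. This proves (i).

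Assume (i). If $E$ did not have holes, there would be distinct $x_n,y_n\in E$ such that $[x_n,y_n]$ lies within $|x_n-y_n|/n$ of $E$. Blowing up at $x_n$ at scale $|x_n-y_n|/\sqrt n$ would give a weak tangent containing a half-line. So $E$ is an $\eta$-snowflake by Lemma \ref{lem:snow}. The rest of the proof uses only this fact and admissibility.

After a dilation, $\diam E\le\frac14$. Let $A$ and $\Phi$ be given by Proposition \ref{prop:random}. Put $b_1=b+1$, and choose $P\ge55b$ so large that the condition on $b_*$ in Lemma \ref{lem:char}(i) holds. This $P$ does not depend on $\zeta$. By Proposition \ref{prop:criterion} it remains to show that $\Phi(E)$ decouples $K$ balls for every $K$.

We prove by induction on $K$ that \eqref{eq:dec} holds with $1+o(1)$ in place of $2$ as $G\to\infty$. The case $K=1$ is trivial. Consider any sequence of configurations of $K\ge2$ balls with $G\to\infty$. Rescale each so that the first centre is $0$ and the set of centres has diameter $1$. Along a subsequence the centres converge. Group them according to their distinct limits $y_1,\dots,y_k$, where $k\ge2$. The sum of the functions in the $i$-th group has spectrum in $B(y_i,o(1))$.

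Apply Lemma \ref{lem:transfer} with $x_i^n=y_i$. Here $\Lambda$ is the group of relations among the vectors $(y_i,1)$, so \eqref{eq:char} holds by (R3) and Lemma \ref{lem:char}(i). Thus the groups decouple with constant $1+o(1)$. Each group has fewer than $K$ members, and the induction hypothesis applies to it. This proves (iii).\hfill\qedsymbol

\subsection{Proof of Corollary \ref{cor}}
Assume (ii). At $\mu$-a.e. $x\in E_i$, every tangent measure of $\mu$ is AD-regular and is a multiple of a limit of measures $\vr_n^{-s}T_{x,\vr_n}(\mu\llcorner E_i)$, see \cite[Lemmas 14.5 and 14.7]{mattila}. So (i) follows by the blow-up argument above.

Assume (i). Let $H_k$ be the closed set of points $x$ such that $\vr^s/k\le\mu(B(x,\vr))\le k\vr^s$ for all $\vr<1/k$. Let $H_{k,l}$ be the closed set of $x\in H_k$ such that every segment $[x,y]$ of length less than $1/l$ contains a point at distance at least $|x-y|/l$ from $H_k$. Suppose that $x\in H_k$ lies in no $H_{k,l}$. Blowing up at the lengths of the offending segments, we obtain a tangent measure whose support contains a segment. Hence the sets $H_{k,l}$ cover $\mu$-almost all of $\R^d$. Cover each of them by countably many compact subsets $E_i$ of small diameter. Then $E_i$ has holes and $(\mu\llcorner E_i,E_i)$ is admissible, so the proof of Theorem \ref{thm:geom} applies.\hfill\qedsymbol

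\subsection{Proof of Theorem \ref{thm:sharp}}
(a) Let $P=p'$. The restriction estimate implies $\mu(B(x,\vr))\le C\vr^s$ for all balls \cite[Lemma 2.1]{DM}. Choose a bounded set $H$ of positive measure such that $\mu(B(x,\vr))\ge c\vr^s$ for $x\in H$ and $\vr\le\vr_0$. Let $Z$ be the set of $z\in\Z^d$ such that $\delta(z+[0,1)^d)$ meets $H$. Then $|Z|\ge c\delta^{-s}$. For every integer $L$ and all small $\delta$, the set $Z$ meets at most $C(L\delta)^{-s}$ cubes of the grid of side $L$.

For $z\in Z$ let $B_z=B(\delta z,2\sqrt d\delta)$, so that $\mu(B_z)\ge c\delta^s$. Let $\nu_z:=T_{\delta z,\delta}(\mu\llcorner B_z)/\mu(B_z)$. On the ball $\Omega:=B(0,1/(13\sqrt d))$ the functions $\hat\nu_z$ are uniformly Lipschitz, and $|\hat\nu_z|\ge\frac12$. Fix $k$. By the pigeonhole principle there is $Z_0\subset Z$ with $|Z_0|\ge\theta_0\delta^{-s}$, where $\theta_0>0$ is independent of $\delta$, such that
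\[
|\hat\nu_z-\hat\nu_{z'}|\le2^{-k}\quad\text{on }\Omega\qquad\text{for all }z,z'\in Z_0.
\]

We find a lacunary Hilbert cube in $Z_0$ by the classical iteration. Fix a large integer $G$ and put $L_0=1$. Suppose that $|Z_{i-1}|\ge\theta_{i-1}\delta^{-s}$. Choose $L_i$ with $CL_i^{-s}(2GL_{i-1}+1)^d\le\theta_{i-1}/2$. Then at least half of the points of $Z_{i-1}$ lie in grid cubes of side $L_i$ which contain more than $(2GL_{i-1}+1)^d$ points of $Z_{i-1}$. Each such point $z$ has a partner $z+h\in Z_{i-1}$ with $GL_{i-1}<|h|_\infty\le L_i$. Let $h_i$ be the most popular difference. Then $Z_i:=Z_{i-1}\cap(Z_{i-1}-h_i)$ has at least $\theta_i\delta^{-s}$ points, with $\theta_i>0$ independent of $\delta$. For small $\delta$ we thus obtain a cube
\[
\mathcal C=z_0+\{0,h_1\}+\dots+\{0,h_k\}\subset Z_0.
\]

Test \eqref{eq:ext} on $f=\sum_{z\in\mathcal C}\1_{B_z}/\mu(B_z)$. The balls are disjoint, so $\|f\|_{L^{1/\gamma}(\mu)}\le C2^{k\gamma}\delta^{-d/P}$. For $\xi\in\Omega$,
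\[
|\widehat{f\mu}(\xi/\delta)|=\Big|\sum_{z\in\mathcal C}e(z\cdot\xi)\hat\nu_z(\xi)\Big|\ge\frac12\prod_{i\le k}|1+e(h_i\cdot\xi)|-1.
\]
Therefore $\int_\Omega\prod_i|1+e(h_i\cdot\xi)|^Pd\xi\le C2^{k(P-b)}$, with $C$ independent of $k$ and $G$. As $G\to\infty$, every fixed nontrivial integer combination of the $h_i$ tends to infinity. So the integral tends to $|\Omega|(2^Pc_P)^k$. Letting $k\to\infty$ we get $c_P\le2^{-b}$, that is $P\ge P_*(b)$.

\medskip
(b) Now $b>10$. Fix $P$ with $P_*(b)<P<p'$, and put $b_1:=b_*>b$. By \eqref{eq:wallis}, $P\ge55b$ and $b_1\le P/2$. Let $A=A(s,d,1)$ be given by Proposition \ref{prop:random}, and let $K$ be given by Proposition \ref{prop:criterion}. We now construct a Cantor set adapted to this $K$.

For a large integer $M$ put $\lambda:=M^{-1/s}$. Call a set of $n$ points $a_i\in[0,1]^d$, $2\le n\le T$, \emph{$T$-dependent} if there are $m>(n-1)/b$ linearly independent vectors $c\in\Z^n$ with
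\[
|c|_\infty\le T,\qquad\sum c_i=0,\qquad\Big|\sum c_ia_i\Big|\le T\lambda.
\]
Choose $2M$ independent uniform points of $[0,1]^d$. For given $n,m$, the expected number of such subsets is at most $C_TM^n\lambda^{dm}=C_TM^{n-bm}=o(M)$. Delete one point from each of them. Letting $T=T(M)$ tend to infinity slowly enough, we obtain sets $\mathcal A_M$ of $M$ points with no $T(M)$-dependent subset.

In particular the points of $\mathcal A_M$ are $T(M)\lambda$-separated. So for large $M$ the maps $x\mapsto a+\lambda x$, $a\in\mathcal A_M$, generate a self-similar set $E\subset[0,2]^d$ with disjoint pieces. Its natural measure $\mu$ is AD-regular of dimension $s$. The distance on $E$ is comparable to an ultrametric, so $E$ is a $1$-snowflake.

Fix a dimensional constant $C_d$. We claim that for large $M$, any $k\le K$ functions $F_i$ with spectra in balls $B(a_i,C_d\lambda)$, for distinct $a_i\in\mathcal A_M$, satisfy
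\begin{equation}\label{eq:node}
\Big\|\sum F_i\Big\|_P\le2^{1/K}\Big(\sum\|F_i\|_P^r\Big)^{1/r}.
\end{equation}
Otherwise take counterexamples with $M\to\infty$. Pass to a subsequence along which $k$ is fixed and the alternative in Lemma \ref{lem:transfer} holds for every $c$. By the choice of $\mathcal A_M$, the elements of $\Lambda$ supported in a nonempty index set $I$ have rank at most $(|I|-1)/b$. So Lemma \ref{lem:char}(ii) gives \eqref{eq:char}, and Lemma \ref{lem:transfer} gives a contradiction.

Fix such an $M$. Apply Proposition \ref{prop:random} with $\zeta=\lambda$, after a dilation which we suppress from the notation. We check that $\Phi(E)$ decouples $K$ balls, with $G=1/\lambda$. Given a configuration of at least two balls, take the smallest cylinder of $E$ whose image contains all the centres, and rescale it to the size of $E$. The balls now have radii $O(\lambda)$, and on this cylinder $\Phi$ differs from a translation by $O(\lambda)$, with dimensional constants. Group the balls according to the subcylinders of the next generation. Up to a translation, the groups lie in balls $B(a_i,C_d\lambda)$, so \eqref{eq:node} applies. There are at least two groups. Repeating the argument within each group, fewer than $K$ times along any branch, we obtain \eqref{eq:dec}.

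By Proposition \ref{prop:criterion}, the AD-regular measure $\Phi_\#\mu$ satisfies $R_{\Phi_\#\mu}(p\to\frac sdp')$.\hfill\qedsymbol

\end{document}
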